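\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\tr}{\tilde\varrho}
\DeclareMathOperator{\Ent}{Ent}
\renewcommand{\phi}{\varphi}

\title[On orbit averaging for self-gravitating systems]
{On orbit averaging for self-gravitating systems with weak collisions}
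\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the self-consistent orbit-averaged Fokker--Planck equation from the plane-symmetric gravitational Vlasov--Poisson--Fokker--Planck system as the collision frequency goes to zero. The initial steady state may be arbitrarily far from thermal equilibrium, and the convergence is uniform in time.
\end{abstract}

\maketitle

\section{Introduction}

A stellar system with weak collisions has two time scales: the period of an orbit and the relaxation time $\nu^{-1}$, where $\nu\ll1$ is the collision frequency. Since the work of Kuzmin and H\'enon \cite{Hen} it has been accepted that on the second scale the system moves through a family of collisionless steady states, and that this motion obeys the {\it orbit-averaged Fokker--Planck equation}. This is a diffusion equation for the distribution of actions. Its coefficients are computed from the orbits in the gravitational field which the distribution itself creates. See \cite[Section 7.4]{BT} and \cite{Cha} for the formal derivation and its history.

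If the field is prescribed, the equation is Kramers' energy diffusion \cite{Kra}, and it is justified by the averaging theorems in \cite{FW,FWe,DLPS}. We know of no justification for a self-consistent field. In that case the fast motion is the nonlinear Vlasov--Poisson flow. Its stability theory \cite{GR,LMR} rests on conserved quantities, and during the time $\nu^{-1}$ the collisions change them by order one. The results for small $\nu$ which do reach this time, such as \cite{Bed,CLN}, concern small perturbations of a homogeneous Maxwellian.

In this work we solve the problem for plane-symmetric systems with Fokker--Planck collisions. The initial state is close to a steady state whose distribution is a decreasing function of the energy with an exponential tail. No smallness of the self-gravity or of the distance to equilibrium is assumed. We show that the orbit-averaged equation has a unique global solution, and that this solution approximates the solution of the kinetic equation on the whole half-line $t\ge0$. The results are stated in Section~\ref{s2}. The convergence is proved in Section~\ref{s3}, and the solution of the averaged equation is constructed in Section~\ref{s4}.

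\medskip
\noindent{\it Notation}. An integral without a differential is taken over $\R^2$ with respect to $dx\,dv$. We set
\[
\|f\|_*=\int(1+|x|+v^2)|f|,\qquad \Ent(f|\bar f)=\int\big(f\log(f/\bar f)-f+\bar f\big).
\]
By $\cS$ we denote the Schwartz class on $\R^2$ or on $[0,\infty)$. We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The constants $C,c>0$ never depend on $\nu$.

\section{The setting and results}\label{s2}

We consider the gravitational Vlasov--Poisson--Fokker--Planck equation
\begin{equation}\label{vpfp}
\p_tf+v\p_xf-\phi_f'(x)\,\p_vf=\nu Qf,\qquad Qf=\p_v(\p_vf+vf),\qquad 0<\nu\le1,
\end{equation}
for a probability density $f(t,x,v)$ on $\R^2$. Here
\[
\rho_f=\int_\R f\,dv,\qquad M_f(x)=\int_{-\infty}^x\rho_f\,dx',\qquad \phi_f(x)=\int_0^x\big(M_f-\tfrac12\big)dx',
\]
so that $\phi_f''=\rho_f$ and $|\phi_f'|\le\frac12$. The equation describes a three-dimensional system whose distribution depends on one space coordinate. The mass, the gravitational constant and the temperature of the bath are removed by the choice of units.

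A positive initial density from $\cS$ defines a unique global solution, which is positive and stays in $\cS$, cf.\ \cite{Deg,VO}.\footnote{Since $\phi_f'$ is bounded, the maximum principle bounds $f$ with any polynomial weight. The equations for the derivatives of order $j$ contain derivatives of $\rho_f$ of order less than $j$ only, so these derivatives are bounded in the same way, by induction.}
We call $f$ {\it centred} if $\int xf=\int vf=0$. This property is preserved in time. Any solution is reduced to a centred one by a shift $(x,v)\mapsto(x-c(t),v-\dot c(t))$ with $\ddot c=-\nu\dot c$.

In the slow time $\tau=\nu t$ the equation becomes
\begin{equation}\label{slow}
\p_\tau f+\nu^{-1}\cT_ff=Qf,\qquad \cT_f=v\p_x-\phi_f'\p_v .
\end{equation}
The energy and the free energy of a density $f$ are
\[
\cE(f)=\tfrac12\int v^2f+W(f),\qquad W(f)=\tfrac12\int_\R M_f(1-M_f)\,dx,\qquad \cF(f)=\cE(f)+\int f\log f .
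\]
Denoting $h_f=\frac12v^2+\phi_f$, for two probability densities we have
\begin{equation}\label{expand}
\cE(f)-\cE(\bar f)=\int h_{\bar f}\,(f-\bar f)-\tfrac12|\phi_f'-\phi_{\bar f}'|^2_{L^2}.
\end{equation}
Along solutions of \eqref{slow},
\begin{equation}\label{Hthm}
\frac{d}{d\tau}\cF(f)=-I(f),\qquad I(f)=\int\frac{(\p_vf+vf)^2}{f}.
\end{equation}
The centred thermal equilibrium is $f_\infty=(8\sqrt{2\pi})^{-1}e^{-v^2/2}\cosh^{-2}(x/4)$.

\begin{definition}
A {\it steady state} is an even probability density $f=F(h_f)$ with $\|f\|_*<\infty$, where $F$ is a positive, continuous and non-increasing function on $[0,\infty)$. It is {\it $\kappa$-regular} if $q:=-F'$ is locally Lipschitz and
\begin{equation}\label{reg}
\kappa^{-1}F\le q\le\kappa F,\qquad |q'|\le\kappa F .
\end{equation}
It is {\it regular} if it is $\kappa$-regular for some $\kappa\ge1$.
\end{definition}

For a steady state we write $\phi=\phi_f$, $h=h_f$, and set
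\[
\varrho(u)=\int_\R F(u+\tfrac12v^2)\,dv,\qquad P(u)=\int_\R v^2F(u+\tfrac12v^2)\,dv .
\]
Then $P'=-\varrho$ and $\phi''=\varrho(\phi)$. Hence
\begin{equation}\label{pressure}
P(\phi)=\tfrac18-\tfrac12(\phi')^2=\tfrac12M_f(1-M_f).
\end{equation}
Conversely, every positive $F$ which satisfies \eqref{reg} and is normalised by $P(0)=\frac18$ defines a regular steady state. Its potential is the solution of $\phi''=\varrho(\phi)$, $\phi(0)=\phi'(0)=0$.

The orbits $\{h=E\}$ are closed curves. We denote by $A(E)$ the area which such an orbit encloses, by $T=A'(E)$ its period, and by $\lan\cdot\ran=\lan\cdot\ran(E)$ the time average over it. In particular,
\[
\sigma(E):=\lan v^2\ran=A/T .
\]
Let $E(s)$ be the function inverse to $A$. We call $g(s)=F(E(s))$, $s\ge0$, the {\it action profile} of $f$. It is the decreasing rearrangement of $f$. By Lemma~\ref{l_lip} below, a regular steady state is determined by its action profile.

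Averaging $Qf$ over the orbits of $f$ we arrive at the orbit-averaged equation
\begin{equation}\label{eff}
\p_\tau g=\p_s\big(D\,\p_sg+sg\big),\qquad D(\tau,s)=s\,T .
\end{equation}
Here $T$ is the period of the orbit of area $s$ {\it in the steady state with the action profile $g(\tau,\cdot)$}. So the equation is nonlinear and nonlocal.

\begin{definition}
A solution of \eqref{eff} on $[0,\tau_*]$ is a family of steady states $\bar f(\tau)$, all $\kappa$-regular with the same $\kappa$, whose action profile $g(\tau,s)$ is Lipschitz and satisfies \eqref{eff} a.e. A global solution is a family which is a solution on every segment $[0,\tau_*]$.
\end{definition}

\begin{theorem}\label{t_eff}
For any regular steady state $\bar f_0$, equation \eqref{eff} has a unique global solution with $\bar f(0)=\bar f_0$. It satisfies
\begin{equation}\label{relax}
\begin{split}
\cE(\bar f(\tau))-\tfrac32&=e^{-2\tau/3}\big(\cE(\bar f_0)-\tfrac32\big),\\
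\cF(\bar f(\tau))-\cF(f_\infty)&\le e^{-2\tau/3}\big(\cF(\bar f_0)-\cF(f_\infty)\big).
\end{split}
\end{equation}
\end{theorem}

We compare $\bar f(\tau)$ with the solutions $f^\nu(\tau)$ of \eqref{slow} whose initial data $f_0^\nu$ are as follows.

\begin{assumption}\label{ass}
The functions $f_0^\nu\in\cS$ are positive centred probability densities, bounded uniformly in $\nu$, and $\Ent(f_0^\nu|\bar f_0)\to0$ as $\nu\to0$, where $\bar f_0$ is a regular steady state.
\end{assumption}

The data $f_0^\nu$ need not be steady or even. If $\bar f_0\in\cS$, one may take $f_0^\nu=\bar f_0$. The next theorem is the main result of the paper.

\begin{theorem}\label{t_main}
Under Assumption~\ref{ass},
\[
\lim_{\nu\to0}\,\sup_{\tau\ge0}\|f^\nu(\tau)-\bar f(\tau)\|_*=0 .
\]
Moreover, $\Ent(f^\nu(\tau)|\bar f(\tau))\to0$ uniformly on bounded intervals of $\tau$.
\end{theorem}

Since decreasing rearrangement is a contraction in $L^1$, we get

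\begin{corollary}
Let $g^\nu(\tau,\cdot)$ be the decreasing rearrangement of $f^\nu(\tau)$. Under Assumption~\ref{ass},
\[
\lim_{\nu\to0}\,\sup_{\tau\ge0}\Big(|g^\nu(\tau)-g(\tau)|_{L^1(0,\infty)}+|\phi'_{f^\nu(\tau)}-\phi'_{\bar f(\tau)}|_{L^\infty}\Big)=0 .
\]
\end{corollary}

\begin{remark}
1) Closeness of the initial data to a steady state is the hypothesis under which \eqref{eff} is derived in physics. One cannot count on the collisionless flow to produce it, since even the linearised plane-symmetric system may have undamped oscillations \cite{HRS}.

2) The proof uses an energy--Casimir functional, as in \cite{Arn,GR}. For fluids with small viscosity such functionals are employed in \cite{GS,DG}; in \cite{DG} they control a vortex dipole for times $\nu^{-a}$, $a<1$. Here the Casimir is built from the solution of \eqref{eff} and changes by order one. The coercivity of the functional comes from McCann's displacement convexity \cite{McC}. The use of relaxation in the averaged equation to pass from bounded intervals to all $\tau\ge0$ is as in \cite{HK}. We replace the restarting argument of that work by the monotonicity \eqref{Hthm}.

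3) We obtain no rate of convergence, and we do not cover profiles with compact support. The problem for spherical systems with the Landau collision operator remains open.
\end{remark}

\subsection{Examples}

\begin{example}
Let the system be prepared in equilibrium at a temperature $\Theta_0>0$ and then coupled to the bath. The isothermal steady states are
\[
f_\Theta(x,v)=\Theta^{-3/2}f_\infty(x/\Theta,v/\sqrt\Theta).
\]
Their action profiles have the form $g=\Theta^{-3/2}g_\infty(\Theta^{-3/2}s)$ and satisfy $D\p_sg=-sg/\Theta$. So for $\Theta=\Theta(\tau)$ the two sides of \eqref{eff} are $-\frac32(\dot\Theta/\Theta)\,\p_s(sg)$ and $(1-\Theta^{-1})\p_s(sg)$. By Theorem~\ref{t_main}, the solution of \eqref{vpfp} with the initial data $f_{\Theta_0}$ stays $o(1)$-close, for all $t\ge0$, to the isothermal state with the temperature
\[
\Theta=1+(\Theta_0-1)e^{-2\nu t/3}.
\]
\end{example}

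\begin{example}
Condition \eqref{reg} holds for the multi-temperature profiles $F=\sum_{j=1}^Nc_je^{-b_jE}$ and for the Fermi--Dirac (Lynden-Bell) profiles $F=c\,(1+e^{b(E-\mu)})^{-1}$, with any $c,c_j,b,b_j>0$ and $\mu\in\R$. After the normalisation $P(0)=\frac18$, Theorem~\ref{t_main} applies to all of them.
\end{example}

\section{Proof of Theorem \ref{t_main}}\label{s3}

In this section the constants depend on $\kappa$, on $\tau_*$ and on $\sup_\nu|f_0^\nu|_{L^\infty}$.

We start with formulas which hold for every steady state. Set
\[
\tr(u)=\int_0^1\varrho(tu)\,dt,\qquad n=\tr^{\,-1/2}.
\]
By \eqref{pressure}, $(\phi')^2=2\phi\,\tr(\phi)$. We introduce the coordinates $(E,\vartheta)$ by
\begin{equation}\label{angle}
\operatorname{sgn}(x)\sqrt{2\phi(x)}=\sqrt{2E}\sin\vartheta,\qquad v=\sqrt{2E}\cos\vartheta .
\end{equation}
Then $E=h$, and
\begin{equation}\label{period}
\cT_f=\frac{1}{n(E\sin^2\vartheta)}\,\p_\vartheta,\qquad T(E)=\int_0^{2\pi}n(E\sin^2\vartheta)\,d\vartheta .
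\end{equation}

Now let the state be $\kappa$-regular. From \eqref{reg} and $P(0)=\frac18$ we get $e^{-\kappa E}\lesssim F\lesssim e^{-E/\kappa}$. So $\varrho(0)\asymp1$ and $\varrho+|\varrho'|\lesssim e^{-u/\kappa}$, whence $\tr\asymp(1+u)^{-1}$ and $|\tr'|\lesssim(1+u)^{-2}$. It follows that
\begin{equation}\label{basic}
\begin{gathered}
|\phi'|\asymp|x|\wedge1,\qquad 1+h\asymp1+|x|+v^2,\\
n\asymp(1+u)^{1/2},\qquad |n'|\lesssim\frac{n}{1+u},\qquad T\asymp(1+E)^{1/2}\asymp(1+A)^{1/3}.
\end{gathered}
\end{equation}

We extend $F$ to $E<0$ by the odd reflection of $\log F$:
\begin{equation}\label{reflect}
F(E)=F(0)^2/F(-E).
\end{equation}
Then \eqref{reg} holds on $\R$ with a larger constant, and $F$ maps $\R$ onto $(0,\infty)$. Let $\eta$ be the inverse function, and set
\[
\beta(y)=-\int_0^y\eta(y')\,dy',\qquad \hat q(y)=q(\eta(y))\asymp y .
\]
Thus $\beta''=1/\hat q$. For a regular steady state $\bar f$ we write $\bar\phi=\phi_{\bar f}$, $\bar h=h_{\bar f}$, take the function $\beta$ which corresponds to $\bar f$, and define
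\[
H(f|\bar f)=\int\big(\beta(f)-\beta(\bar f)\big)+\cE(f)-\cE(\bar f).
\]
Note that $H(f|f_\infty)=\cF(f)-\cF(f_\infty)$.

The theorem follows from three lemmas, which are proved in Subsections~\ref{ss1} and~\ref{ss3}.

\begin{lemma}\label{l_coer}
Let $\bar f$ be a $\kappa$-regular steady state, and let $f$ be a positive bounded centred probability density with $\|f\|_*<\infty$. Then $H=H(f|\bar f)$ satisfies
\begin{equation}\label{coer}
H\asymp\Ent(f|\bar f),\qquad |\phi_f'-\bar\phi'|^2_{L^2}\lesssim H,
\end{equation}
and for any $L\ge1$
\begin{equation}\label{ckp}
\|f-\bar f\|_*\lesssim H^{1/2}+H,\qquad \int_{\{\bar h>L\}}(1+\bar h)|f-\bar f|\lesssim H+e^{-cL}.
\end{equation}
\end{lemma}

\begin{lemma}\label{l_finite}
Let Assumption~\ref{ass} hold, and let $\bar f$ be a solution of \eqref{eff} on $[0,\tau_*]$ with $\bar f(0)=\bar f_0$. Then $\sup_{\tau\le\tau_*}H(f^\nu(\tau)|\bar f(\tau))\to0$ as $\nu\to0$.
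\end{lemma}

\begin{lemma}\label{l_relax}
Any solution of \eqref{eff} satisfies \eqref{relax}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t_main}]
Let $\bar f$ be the global solution, constructed in Section~\ref{s4}. The assertion on the entropy follows from Lemma~\ref{l_finite} and \eqref{coer}. To prove the first assertion we fix $\delta\in(0,1)$.

i) By Lemma~\ref{l_relax} there is $\tau_*$ such that $\cF(\bar f(\tau))-\cF(f_\infty)\le\delta$ for all $\tau\ge\tau_*$.

ii) By Lemma~\ref{l_finite} and \eqref{ckp}, $\sup_{\tau\le\tau_*}\|f^\nu(\tau)-\bar f(\tau)\|_*\to0$. At $\tau=\tau_*$ we write
\[
\cF(f^\nu)=\Ent(f^\nu|\bar f)+\int f^\nu\log\bar f+\cE(f^\nu).
\]
Here $|\log\bar f|\lesssim1+|x|+v^2$, and $\cE$ is continuous in the norm $\|\cdot\|_*$. So $\cF(f^\nu(\tau_*))\to\cF(\bar f(\tau_*))$.

iii) By i), ii) and \eqref{Hthm}, for all small $\nu$ we have $H(f^\nu(\tau)|f_\infty)\le2\delta$ for every $\tau\ge\tau_*$. Applying \eqref{ckp} with the steady state $f_\infty$, we get
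\[
\|f^\nu(\tau)-f_\infty\|_*+\|\bar f(\tau)-f_\infty\|_*\le C\sqrt\delta\qquad\forall\,\tau\ge\tau_*,
\]
with an absolute constant $C$. Together with ii) this proves the theorem, since $\delta$ is arbitrary.
\end{proof}

\subsection{Proof of Lemma \ref{l_coer}}\label{ss1}

i) Set $\psi=\phi_f-\bar\phi$. Since $\beta'(\bar f)=-\bar h$, relation \eqref{expand} gives
\begin{equation}\label{B}
H=B-\tfrac12|\psi'|^2_{L^2},\qquad B=\int\Big(\int_{\bar f}^f\big(\bar h-\eta(y)\big)\,dy\Big).
\end{equation}
The inner integral equals the integral of $|\bar h-\eta(y)|$ over the segment between $\bar f$ and $f$. It is the Taylor remainder of $\beta$ at $\bar f$, and $\beta''\asymp1/y$. Hence $B\asymp\Ent(f|\bar f)$, and to get \eqref{coer} it suffices to show that $|\psi'|_{L^2}^2\lesssim H$.

ii) Let $S(E)=\int_E^\infty F\,dE'$. By convexity, $\beta(y)\ge-Ey-S(E)$, with equality for $y=F(E)$. We define $\varrho(u)$ and $P(u)$ for all real $u$ using \eqref{reflect}. Then $P(u)=\int_\R S(u+\frac12v^2)\,dv$, and \eqref{reg} implies
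\begin{equation}\label{Prho}
P\asymp\varrho\asymp-\varrho' .
\end{equation}
For $\ell>0$ define $u$ by $\varrho(u)=1/\ell$, and put $V(\ell)=-u-\ell P(u)$. Then
\[
V'(\ell)=-P(u),\qquad V''(\ell)=\ell^{-2}\varrho(u)/|\varrho'(u)|\asymp\ell^{-2}.
\]
Taking $E=u+\frac12v^2$ with $\varrho(u)=\rho_f(x)$ in the inequality for $\beta$, we obtain
\[
\int_\R\big(\beta(f)+\tfrac12v^2f\big)dv\ge\rho_f\,V(1/\rho_f),
\]
with equality for $f=\bar f$.

Let $X(m)$, $0<m<1$, be the function inverse to $M_f$, and let $\ell(m)=X'(m)=1/\rho_f(X(m))$. Define $\bar X$ and $\bar\ell$ in the same way for $\bar f$. Then
\begin{equation}\label{Wlag}
W(f)=\int_0^1\tfrac12m(1-m)\,\ell\,dm .
\end{equation}
By \eqref{pressure}, $V'(\bar\ell)=-\frac12m(1-m)$. Therefore
\[
H\ge\int_0^1\big(V(\ell)-V(\bar\ell)-V'(\bar\ell)(\ell-\bar\ell)\big)dm\gtrsim\int_0^1\Lambda(\ell/\bar\ell)\,dm,
\]
where $\Lambda(t)=t-1-\log t$.

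iii) We write $\ell/\bar\ell-1=t_1+t_2$, where $t_1$ is supported on the set $\{\ell\le2\bar\ell\}$ and $t_2$ on its complement. By ii), $|t_1|^2_{L^2}+|t_2|_{L^1}\lesssim H$. By \eqref{pressure} and \eqref{Prho}, $\bar\ell\asymp(m(1-m))^{-1}$. So by Hardy's inequality the operator $t\mapsto\int_{1/2}^mt\,\bar\ell\,dm'$ is bounded in $L^1(0,1)$ and in $L^2(0,1)$. Both densities are centred, so $X-\bar X$ has zero mean. Hence
\[
X-\bar X=Y_1+Y_2,\qquad |Y_1|^2_{L^2}+|Y_2|_{L^1}\lesssim H .
\]
The function $M_{\bar f}$ is bounded and Lipschitz, and $M_{\bar f}(\bar X(m))=m$. Thus, by Fubini's theorem,
\[
\begin{split}
|\psi'|^2_{L^2}&=2\int_0^1dm\int_{\bar X(m)}^{X(m)}\big(M_{\bar f}(x)-m\big)dx\\
&\lesssim\int_0^1|X-\bar X|^2\wedge|X-\bar X|\,dm\lesssim\int_0^1\big(Y_1^2+|Y_2|\big)dm\lesssim H .
\end{split}
\]
This proves \eqref{coer}.

iv) The bounds \eqref{ckp} are weighted Pinsker inequalities, cf.\ \cite{BV}. For $t\ge0$ Young's inequality gives
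\[
t|f-\bar f|\le f\log(f/\bar f)-f+\bar f+\tfrac12t^2e^t\bar f .
\]
We take $t=\varepsilon(1+\bar h)$ and integrate. The first bound follows if $\varepsilon=H^{1/2}\wedge(2\kappa)^{-1}$, and the second if $\varepsilon=(2\kappa)^{-1}$. \qed

\subsection{Two lemmas on regular steady states}

\begin{lemma}\label{l_corr}
Let $f$ be a $\kappa$-regular steady state, and let $\gamma(x)$ be an even Lipschitz function with $\gamma(0)=0$ and $|\gamma'|\lesssim|x|\wedge1$. Then $\lan\gamma\ran(0)=0$ and $|\p_E\lan\gamma\ran|\lesssim1$. Besides, there is a locally Lipschitz function $\chi(x,v)$ such that
\[
\cT_f\chi=\gamma-\lan\gamma\ran(h),\qquad |\chi|\lesssim(1+h)^{3/2},\qquad|\nabla\chi|\lesssim1+h .
\]
\end{lemma}

\begin{proof}
By \eqref{basic}, $\gamma=G(\phi)$, where $G(0)=0$ and $|G'|\lesssim1$. The function $N=n(E\sin^2\vartheta)$ satisfies $N\lesssim(1+E)^{1/2}$ and $|\p_EN|\lesssim N/(1+E)$. So the assertions on
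\[
\lan\gamma\ran=T^{-1}\int_0^{2\pi}G(E\sin^2\vartheta)N\,d\vartheta
\]
follow by differentiation. Set $\chi=\int_0^\vartheta(G(E\sin^2\vartheta')-\lan\gamma\ran)N\,d\vartheta'$. This function is $2\pi$-periodic in $\vartheta$ and solves the equation, by \eqref{period}. It satisfies
\[
|\chi|+|\p_\vartheta\chi|\lesssim E(1+E)^{1/2},\qquad|\p_E\chi|\lesssim(1+E)^{1/2}.
\]
The $x$-derivative of the left-hand side of the first relation in \eqref{angle} is $1/n\lesssim1$. Hence $|\nabla\chi|\lesssim E^{1/2}|\p_E\chi|+E^{-1/2}|\p_\vartheta\chi|\lesssim1+E$.
\end{proof}

\begin{lemma}\label{l_lip}
Let $f_1,f_2$ be $\kappa$-regular steady states with action profiles $g_1,g_2$, and let $d=\int_0^\infty(1+s)^{1/3}|g_1-g_2|\,ds$. Then
\[
|\phi_1'-\phi_2'|_{L^2}\lesssim d,\qquad|E_1(s)-E_2(s)|\lesssim(1+s)^{1/3}d .
\]
\end{lemma}

\begin{proof}
The density $f_{12}=g_1(A_2(h_2))$ is even and equimeasurable with $f_1$. Let $\phi_{12}$ be its potential. By \eqref{coer} and \eqref{expand},
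\[
\begin{split}
\cE(f_{12})-\cE(f_1)&=H(f_{12}|f_1)\ge c\,|\phi_{12}'-\phi_1'|^2_{L^2},\\
\cE(f_{12})-\cE(f_2)&=\int_0^\infty E_2\,(g_1-g_2)\,ds-\tfrac12|\phi_{12}'-\phi_2'|^2_{L^2}.
\end{split}
\]
Hence $c\,|\phi_1'-\phi_2'|^2_{L^2}\le\cE(f_2)-\cE(f_1)+\int_0^\infty E_2(g_1-g_2)\,ds$. Adding the same inequality with the indices exchanged, we find
\begin{equation}\label{lip1}
|\phi_1'-\phi_2'|^2_{L^2}\lesssim\int_0^\infty(E_2-E_1)(g_1-g_2)\,ds .
\end{equation}
On the sets $\{h_i\le E_i(s)\}$, $i=1,2$, we have $|x|\lesssim(1+s)^{2/3}$. So there
\[
|h_1-h_2|\le|x|^{1/2}|\phi_1'-\phi_2'|_{L^2}\lesssim(1+s)^{1/3}|\phi_1'-\phi_2'|_{L^2}.
\]
Both sets have area $s$, so $|E_1(s)-E_2(s)|$ satisfies the same bound. Inserting it in \eqref{lip1} completes the proof.
\end{proof}

A local correspondence between rearrangement classes and steady states, for the 2D Euler equation, is established in \cite{CS}. Here the correspondence is global due to Lemma~\ref{l_coer}.

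\subsection{Proofs of Lemmas \ref{l_finite} and \ref{l_relax}}\label{ss3}

Let $\bar f$ be a solution of \eqref{eff} on $[0,\tau_*]$. Now $F,q,\sigma,\beta$ depend on $\tau$, and relations for their derivatives are understood a.e. Since $D\p_sg=-Aq$, equation \eqref{eff} reads
\begin{equation}\label{gtau}
\p_\tau g=F-q-\sigma(q+q')\quad\text{at }E=E(\tau,s).
\end{equation}
Hence $|\p_\tau g|\lesssim\exp(-cs^{2/3})$, and Lemma~\ref{l_lip} applies to the states $f_i=\bar f(\tau_i)$ with $d\lesssim|\tau_1-\tau_2|$. For a point $(x,v)$ and $s=A_1(h_1(x,v))$ we have
\[
f_1-f_2=\big(g_1(s)-g_2(s)\big)+\big(F_2(E_2(s))-F_2(h_2)\big),
\]
where $|E_2(s)-h_2|\le|E_2(s)-E_1(s)|+|h_1-h_2|\lesssim(1+h_1)^{1/2}d$. So $\bar f$ and $F$ are Lipschitz in $\tau$, and
\[
|\p_\tau\bar f|\lesssim e^{-c(|x|+v^2)}.
\]
Consequently, the even function $\gamma:=\p_\tau\bar\phi$ satisfies $|\gamma''|\lesssim e^{-c|x|}$ and $\gamma(0)=\gamma'(0)=\gamma'(\pm\infty)=0$. It is therefore bounded, and $|\gamma'|\lesssim|x|e^{-c|x|}$.

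We set
\[
\alpha=\lan\gamma\ran,\qquad r_1=v^2-\sigma(\bar h)=-2\big(\bar\phi-\lan\bar\phi\ran(\bar h)\big),\qquad r_2=\gamma-\alpha(\bar h).
\]
By Lemma~\ref{l_corr}, the functions $\sigma$ and $\alpha$ are Lipschitz in $E$ and vanish at $E=0$. Also $r_j=\cT_{\bar f}\chi_j$, $j=1,2$, with $\chi_j$ as in that lemma.

Differentiating the formula $A=2\int_\R(2(E-\bar\phi))_+^{1/2}dx$ we get $\p_\tau A=-T\alpha$. Since $F=g\circ A$, it follows from \eqref{gtau} that
\begin{equation}\label{Ftau}
\p_\tau F=F-q-\sigma(q+q')+\alpha q,\qquad E\ge0 .
\end{equation}
We have $\p_\tau\bar f=\p_\tau F-q\gamma$ and $Q\bar f=F-q-v^2(q+q')$, where $F,q,q'$ are evaluated at $\bar h$. Thus
\begin{equation}\label{resid}
\p_\tau\bar f-Q\bar f=r_1(q+q')-r_2\,q .
\end{equation}
In particular, this function has zero average over every orbit.

\begin{proof}[Proof of Lemma \ref{l_finite}]
We abbreviate $f=f^\nu$, $w=f-\bar f$, $\psi=\phi_f-\bar\phi$ and $H=H(f|\bar f)$. Subscripts $\tau$ and $v$ denote partial derivatives.

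i) {\it The derivative of $H$.} Set
\[
K(y)=y-\hat q(y),\qquad \Xi(y)=\int_0^y\frac{K}{\hat q}\,dy',\qquad \Psi=\beta_\tau+\Xi .
\]
The function $K$ is continuous in $(\tau,y)$, and $K'(y)=1+(q'/q)(\eta(y))$ is bounded. The transport term in \eqref{slow} changes neither $\cE(f)$ nor the distribution of the values of $f$. Therefore\footnote{To handle the singularity of $\beta$ at zero, replace $\beta(y)$ by $\beta(y+\varepsilon)-\beta(\varepsilon)$ and let $\varepsilon\to0$ in the identity integrated in time. This is legitimate since $\beta''\asymp1/y$, $|\beta_\tau|\lesssim y(1+|\log y|)$ by the formulas in step ii), and $I(f)$ is integrable in time.}
\[
\begin{split}
\frac{d}{d\tau}\Big(\int\beta(f)+\cE(f)\Big)&=\int\beta_\tau(f)-\int\Big(\frac{f_v}{\hat q(f)}+v\Big)(f_v+vf)\\
&=-\int\frac{(f_v+v\hat q(f))^2}{\hat q(f)}+\int\big(\Psi(f)-v^2K(f)\big).
\end{split}
\]
In the second line we wrote $f_v+vf=f_v+v\hat q+vK$ and used that $-\int v\,\p_v\Xi(f)=\int\Xi(f)$.

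For $\bar f$ we have $\beta'(\bar f)+\bar h=0$, so the derivative of $\int\beta(\bar f)+\cE(\bar f)$ is $\int\beta_\tau(\bar f)$. Also $\int\Xi(\bar f)=\int v^2K(\bar f)$, since $\bar f_v=-v\hat q(\bar f)$. Hence
\begin{equation}\label{dH1}
\frac{dH}{d\tau}\le\int\Big(\Psi(f)-\Psi(\bar f)-v^2\big(K(f)-K(\bar f)\big)\Big).
\end{equation}

ii) {\it The quadratic part.} Differentiating the identity $\beta'(\tau,F(\tau,E))=-E$ in $\tau$, we get $\beta'_\tau=-F_\tau/q$. So
\[
\Psi'(y)=(F-q-F_\tau)/q\quad\text{at }E=\eta(y).
\]
If $\eta(y)\ge0$, then by \eqref{Ftau} this equals $\sigma(\eta(y))K'(y)-\alpha(\eta(y))$.

To treat the case $\eta(y)<0$, consider the ratio $b=q/F$, which is an even Lipschitz function of $E$. By \eqref{Ftau}, $\p_\tau\log F=1-b(0)+O(|E|)$ for $E\ge0$. By \eqref{reflect} the same holds for $E<0$. Hence $\Psi'(y)=O(|\eta(y)|)$ if $\eta(y)<0$.

Since $\bar h\ge0$ and $|\sigma(\bar h)|+|\alpha(\bar h)|\lesssim\bar h$, in both cases
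\[
|\Psi'(y)-\sigma(\bar h)K'(y)+\alpha(\bar h)|\lesssim|\eta(y)-\bar h| .
\]
We integrate this in $y$ between $\bar f$ and $f$, and use \eqref{B} together with $B\lesssim H$. Then \eqref{dH1} becomes
\begin{equation}\label{dH2}
\frac{dH}{d\tau}\le J+CH,\qquad J=-\int r_1\big(K(f)-K(\bar f)\big)+\int r_2\,w-\int\gamma\,w .
\end{equation}
The term $J$ is of first order in $w$. It remains to show that it is negligible after integration in time.

iii) {\it Fast oscillations.} Let $\Gamma(\tau,y)$ be a continuous function, and let $\chi\in L^\infty(0,\tau_*;W^{1,\infty}(\R^2))$ vanish outside a fixed disc. We claim that
\begin{equation}\label{osc}
\sup_{\tau\le\tau_*}\Big|\int_0^\tau d\tau'\int\Gamma(\tau',f)\,\cT_f\chi\Big|\to0\qquad\text{as }\nu\to0 .
\end{equation}
Indeed, $|f|_{L^\infty}\le e^\tau|f_0^\nu|_{L^\infty}$ by the maximum principle. Also $\frac{d}{d\tau}\int f^2=\int f^2-2\int f_v^2$, so $\int_0^{\tau_*}d\tau\int f_v^2\lesssim1$. If $\Gamma$ and $\chi$ are smooth, we multiply the equation
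\[
\p_\tau\big(\Gamma(\tau,f)\big)+\nu^{-1}\cT_f\Gamma(\tau,f)=\Gamma_\tau+\Gamma_y\,Qf
\]
by $\nu\chi$ and integrate by parts. This shows that the expression in \eqref{osc} is $O(\nu)$. Since $f$ and $\phi_f'$ are bounded uniformly in $\nu$, the general case follows by approximating $\Gamma$ uniformly on compact sets and $\chi$ in $L^1(0,\tau_*;W^{1,1})$.

iv) {\it The linear part.} Fix $L\ge1$ and a smooth function $\theta_0:\R\to[0,1]$, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Put $\theta=\theta_0(\bar h/L)$ and $\chi_j^L=\theta\chi_j$. Then, uniformly in $L$,
\[
\cT_f\chi_j^L=\theta r_j-\psi'\,\p_v\chi_j^L,\qquad|\p_v\chi_j^L|+|r_j|\lesssim1+\bar h .
\]
For two functions of $\tau$ let us write $a\simeq a'$ if $a-a'$ is a sum of two terms of the following kind. The first is bounded by $C(H+e^{-cL})$ with $C,c$ independent of $L$. The integral of the second over $[0,\tau]$ goes to zero with $\nu$, uniformly in $\tau\le\tau_*$, when $L$ is fixed.

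By the second bound in \eqref{ckp} we may insert $\theta$ in the first two integrals in $J$. The integrals $\int\theta r_1K(\bar f)$ and $\int\theta r_2\bar f$ vanish, as $r_j$ have zero averages over the orbits. Applying \eqref{osc} to the pairs $(K,\chi_1^L)$ and $(y,\chi_2^L)$, we get
\[
J\simeq-\int\psi'\,\p_v\chi_1^L\,K(f)+\int\psi'\,\p_v\chi_2^L\,f-\int\gamma w .
\]
Next, $|\psi'|_{L^\infty}\le|w|_{L^1}\lesssim1\wedge H^{1/2}$, and so $|\psi'|_{L^\infty}\|w\|_*\lesssim H$ by \eqref{ckp}. Hence we may replace $f$ by $\bar f$ in the first two integrals.

We have $\p_vK(\bar f)=-v(q+q')$ and $v\psi'=\cT_{\bar f}\psi$. Integrating by parts, first in $v$ and then along the orbits, we obtain
\[
\int\psi'\,\p_v\chi_1^L\,K(\bar f)=\int(\cT_{\bar f}\psi)\,\chi_1^L\,(q+q')=-\int\psi\,\theta\,r_1(q+q').
\]
Similarly, $\int\psi'\,\p_v\chi_2^L\,\bar f=-\int\psi\,\theta\,r_2\,q$. Now we use \eqref{resid} and remove the factor $\theta$. As $|\psi|\le|x|$, the latter costs $O(e^{-cL})$. We arrive at
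\[
J\simeq\int\psi\,(\p_\tau\bar f-Q\bar f)-\int\gamma w=\int_\R\big(\psi\gamma''-\gamma\psi''\big)dx=0 .
\]

v) By \eqref{dH2} and iv),
\[
H(\tau)\le H(0)+C\int_0^\tau H\,d\tau'+Ce^{-cL}+o(1),\qquad\tau\le\tau_* .
\]
Here $H(0)\to0$ by Assumption~\ref{ass} and \eqref{coer}. By Gronwall's lemma,
\[
\limsup_{\nu\to0}\,\sup_{\tau\le\tau_*}H\lesssim e^{-cL}.
\]
Letting $L\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_relax}]
By \eqref{resid}, the function $\p_\tau\bar f-Q\bar f$ is orthogonal to $\bar h$ and to $\log\bar f$. Hence
\begin{equation}\label{dEF}
\frac{d}{d\tau}\cE(\bar f)=1-\int v^2\bar f,\qquad\frac{d}{d\tau}\cF(\bar f)=-I(\bar f).
\end{equation}
By \eqref{pressure}, $W(\bar f)=\int_\R P(\bar\phi)\,dx=\int v^2\bar f$. So $\cE(\bar f)=\frac32\int v^2\bar f$, and the first relation in \eqref{relax} follows.

Let $\mathcal G(v)$ be the standard Gaussian density and $e=\Ent(\bar f|\rho_{\bar f}\,\mathcal G)$. In the notation of Subsection~\ref{ss1}, for the state $f_\infty$ we have $1/\ell_\infty=\frac12m(1-m)$. So \eqref{Wlag} gives
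\[
\cF(\bar f)-\cF(f_\infty)=e+\int_0^1\Lambda(\bar\ell/\ell_\infty)\,dm .
\]
By \eqref{pressure}, the ratio $\bar\ell/\ell_\infty=P(\bar\phi)/\rho_{\bar f}$ is the second moment of the conditional law of $v$, given $x=\bar X(m)$. A law with second moment $\Theta$ has entropy at least $\frac12\Lambda(\Theta)$ relative to $\mathcal G$. Hence the last integral is at most $2e$. The Gaussian logarithmic Sobolev inequality \cite{Gro}, applied for each $x$, gives $e\le\frac12I(\bar f)$. Thus
\[
\cF(\bar f)-\cF(f_\infty)\le\tfrac32I(\bar f),
\]
and \eqref{dEF} implies the second relation in \eqref{relax}.
\end{proof}

\section{Proof of Theorem \ref{t_eff}}\label{s4}

Let $\bar f_0$ be $\kappa$-regular. We convolve $\log F_0$, extended by \eqref{reflect}, with a smooth kernel of width $\delta\le1$, and add a constant to restore the normalisation $P(0)=\frac18$. This gives steady states $f_{0,\delta}\in\cS$ whose profiles belong to $\cS$. They are $C(\kappa)$-regular and converge to $\bar f_0$ pointwise as $\delta\to0$. By dominated convergence, $\Ent(f_{0,\delta}|\bar f_0)\to0$.

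So the data $f_0^\nu=f_{0,\nu}$ satisfy Assumption~\ref{ass}. By Lemma~\ref{l_finite}, any solution of \eqref{eff} which starts at $\bar f_0$ is the limit of the corresponding $f^\nu$, and hence it is unique. Relations \eqref{relax} are given by Lemma~\ref{l_relax}. It remains to construct a solution on an arbitrary segment $[0,\tau_*]$. We do this by freezing the coefficient $D$ on short time intervals.

Below, primes on $D$, $g$ and $p$ denote derivatives in $s$, and $\zeta(s)=(1+s)^{-1/3}$. The first lemma uses a rearrangement iteration, as in \cite{ET}.

\begin{lemma}\label{l_exist}
Let $f$ be a steady state, and let $g\in\cS$ be positive and non-increasing, with $\int_0^\infty g\,ds=1$. Then there is a steady state with the action profile $g$ whose energy is at most $\cE(g(A(h)))$, where $A$ and $h$ correspond to $f$.
\end{lemma}

\begin{proof}
Put $f_0=f$ and $f_{k+1}=g(A_k(h_k))$, where $h_k=h_{f_k}$ and $A_k(E)$ is the area of the set $\{h_k\le E\}$. Among the densities equimeasurable with $g$, the density $f_{k+1}$ has the smallest integral against $h_k$. So by \eqref{expand}
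\[
\cE(f_{k+1})\le\cE(f_k)-\tfrac12|\phi_{k+1}'-\phi_k'|^2_{L^2},\qquad k\ge1 .
\]
Thus $\phi_{k+1}'-\phi_k'\to0$ in $L^2$. The potentials $\phi_k$ are even, convex and $\frac12$-Lipschitz, and
\[
\int_0^\infty\big(\tfrac14-(\phi_k')^2\big)dx=W(f_k)\le\cE(f_1).
\]
So along a subsequence $\phi_k$ and $\phi_{k+1}$ converge locally uniformly to the same convex function $\phi_*$, and $\phi_*'(+\infty)=\frac12$. Then $f_{k+1}$ converges pointwise to $f_*=g(A_*(h_*))$, where $A_*$ and $h_*$ are defined by $\phi_*$. All these densities have unit mass, so the convergence holds in $L^1$, and $\phi_*=\phi_{f_*}$. The bound on the energy follows from Fatou's lemma.
\end{proof}

\begin{lemma}\label{l_D}
Let $f$ be a steady state with an action profile from $\cS$, and let $F(0)+\cE(f)\le C_0$. Then $T$ is a smooth function of $s\ge0$ with polynomially bounded derivatives, $\varrho\in\cS$, and the following holds.

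{\rm a)} With constants which depend only on $C_0$,
\[
T\asymp(1+E)^{1/2}\asymp\zeta^{-1},\qquad T\le D'\le\tfrac32T,\qquad|D'-D'(0)|^2\lesssim D .
\]

{\rm b)} If $|\varrho'|\le C_1(1+u)^{-3}$, then $|T_E|\lesssim T$ and $|D''|\lesssim1$. If in addition $|\varrho''|\le a(1+u)^{-4}$, then $|D'''|\lesssim(1+a)\zeta$. Here the constants depend only on $C_0$ and $C_1$.
\end{lemma}

\begin{proof}
a) We have $\varrho(0)\le2F(0)+P(0)$ and $u\tr(u)\le\frac18$, so $\tr\lesssim(1+u)^{-1}$. For $x>0$ the function $\phi'$ is increasing and concave, and $\int_0^\infty(\frac14-(\phi')^2)dx\le C_0$. Hence $\phi'\gtrsim x\wedge1$. As $\phi\le x\phi'$, this implies $\tr(\phi)=(\phi')^2/(2\phi)\gtrsim(1+\phi)^{-1}$. Now the first assertion follows from \eqref{period}.

The smoothness is obtained by induction, starting from $A\in C^1$. If $A\in C^j$ has polynomially bounded derivatives, then $F=g\circ A$ and $\varrho$ are $C^j$ with rapidly decreasing derivatives. So $n$ and $T=A'$ are $C^j$ with polynomially bounded derivatives.

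Since $\varrho$ is non-increasing, we have
\[
0\le un'=\tfrac12n\,(1-\varrho/\tr)\le\tfrac12n .
\]
Hence $0\le ET_E\le\frac12T$ and $\sigma=A/T\le E$. As $D'=T+\sigma T_E$, the second assertion follows.

For $E\ge1$ the third assertion holds since $T^2\lesssim sT$. Let $E\le1$. The formula $\varrho(u)=\sqrt2\int_u^\infty F(E')(E'-u)^{-1/2}dE'$ shows that $\varrho(0)-\varrho(u)\le2\sqrt{2u}\,F(0)$. Therefore $n(u)-n(0)+un'(u)\lesssim\sqrt u$ for $u\le1$, and $|D'-D'(0)|\lesssim\sqrt E\asymp\sqrt D$.

b) We use the identities
\[
\tr^{(j)}(u)=\int_0^1t^j\varrho^{(j)}(tu)\,dt,\qquad u\tr^{(j+1)}=\varrho^{(j)}-(j+1)\tr^{(j)}.
\]
They give $|\tr'|+u|\tr''|\lesssim(1+u)^{-2}$ and $|\tr''|+u|\tr'''|\lesssim a(1+u)^{-3}$. So
\[
|n'|+u|n''|\lesssim n,\qquad|n''|+u|n'''|\lesssim(1+a)n .
\]
By \eqref{period} the same bounds hold for $T$ as a function of $E$. Finally,
\[
D''=T^{-1}\big((1+\sigma_E)T_E+\sigma T_{EE}\big),\qquad\sigma_E=1-\sigma T_E/T,\qquad 0\le\sigma\le E .
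\]
Hence $|D''|+|\sigma_{EE}|\lesssim1$ and $|\p_ED''|\lesssim1+a$. It remains to note that $D'''=T^{-1}\p_ED''$.
\end{proof}

\subsection{The approximate solution}

Let $\tau_j=j\delta$. We start from the steady state $f_0=f_{0,\delta}$. Suppose that a steady state $f_j$ with an action profile $g(\tau_j)\in\cS$ is constructed. On the segment $[\tau_j,\tau_{j+1}]$ we solve the linear equation
\begin{equation}\label{lin}
g_\tau=(Dg'+sg)'=Dg''+(D'+s)g'+g=:\cL_0g,
\end{equation}
where $D$ is the coefficient of $f_j$.

In the variable $z\in\R^2$, $s=|z|^2$, this is the locally uniformly parabolic equation
\[
g_\tau=\tfrac14\operatorname{div}(T\nabla g)+\tfrac12\operatorname{div}(zg)
\]
with smooth coefficients. The functions $e^{C_N\tau}(1+s)^{-N}$ are supersolutions. So exhaustion by discs gives a positive, radial and rapidly decreasing solution. Local Schauder estimates, whose constants grow polynomially in $|z|$, show that it stays in $\cS$. The integral $\int_0^\infty g\,ds=1$ is conserved.

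The functions $p=-g'$ and $p'$ satisfy
\begin{align}
p_\tau&=\cL_1p,&\cL_1&=D\p_s^2+(2D'+s)\p_s+D''+2,\label{peq}\\
p'_\tau&=\cL_2p'+D'''p,&\cL_2&=D\p_s^2+(3D'+s)\p_s+3D''+3 .\label{weq}
\end{align}
At $s=0$ the diffusion coefficient vanishes and the drift is positive. So for functions which are smooth up to $s=0$ and vanish at infinity, the maximum principle for $\cL_0,\cL_1,\cL_2$ holds without a boundary condition. It also holds if a bounded potential is added. Here we use that on each step $D''$ is bounded, by Lemma~\ref{l_D}.

In particular, $p\ge0$. So Lemma~\ref{l_exist}, applied to $f_j$ and $g(\tau_{j+1})$, provides the next steady state $f_{j+1}$.

\subsection{Estimates}

We show that for $\tau_j\le\tau_*$ the states $f_j$ are regular uniformly in $\delta$. The constants below depend only on $\kappa$ and $\tau_*$. At $\tau=0$ we have $p=q/T\asymp\zeta g$ and $|p'|=T^{-2}|q'-T_Ep|\lesssim\zeta^2g$.

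i) By the maximum principle, $g\le e^\tau g(0,0)$. If $E_j(s)$ corresponds to $f_j$, then $E_j'=1/T$, and on $[\tau_j,\tau_{j+1}]$
\[
\frac{d}{d\tau}\int_0^\infty E_j\,g\,ds=-\int_0^\infty\big(sg'+sg/T\big)ds\le1 .
\]
So Lemma~\ref{l_exist} and \eqref{expand} give $\cE(f_{j+1})\le\cE(f_j)+\delta$. Hence Lemma~\ref{l_D}.a) holds on all steps with the same constants.

ii) Let $\omega=\exp(-\lambda(1+s)^{2/3})$. Since $D'\ge0$ and $D\zeta^4\lesssim1$,
\[
\cL_0\omega/\omega\le\tfrac23\lambda s\zeta\big(\tfrac23\lambda T\zeta-1\big)+C\le C
\]
if $\lambda>0$ is small. Hence $g\lesssim\omega$, and $F\lesssim e^{-cE}$ for every state $f_j$.

iii) We write \eqref{peq} as $p_\tau=(Dp)''+sp'+2p$, multiply it by $p^2$ and integrate. This gives
\[
\begin{split}
\frac13\frac{d}{d\tau}\int_0^\infty p^3ds={}&-\frac13D'(0)\,p(\tau,0)^3+\frac53\int_0^\infty p^3ds\\
&-2\int_0^\infty\Big(Dp\,(p')^2+\big(D'-D'(0)\big)p^2p'\Big)ds .
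\end{split}
\]
Since $|D'-D'(0)|^2\lesssim D$, the right-hand side is at most $C\int_0^\infty p^3ds$. Thus $|p|_{L^3}\lesssim1$.

For the state $f_j$ we have $q=Tp$. So $\int_u^{u+1}q^3dE\lesssim1+u$, while $\int_u^\infty q\,dE=F(u)\lesssim e^{-cu}$. By interpolation the norm of $q$ in $L^{5/2}(u,u+1)$ is $O(e^{-cu})$, with a smaller $c$. H\"older's inequality now gives
\[
|\varrho'(u)|=\sqrt2\int_u^\infty q(E)(E-u)^{-1/2}dE\lesssim e^{-cu}.
\]
So by Lemma~\ref{l_D}.b), $|T_E|\lesssim T$ and $|D''|\lesssim1$ on all steps.

iv) Let $\mu=\lambda(\tau)\zeta(s)$ and $Z=\mu g-p$. From \eqref{lin} and \eqref{peq},
\[
\begin{split}
&Z_\tau-\cL_1Z+(2D\mu'+D'\mu)Z\\
&\qquad=\Big(\mu_\tau-D\mu''-(2D'+s)\mu'-(D''+1)\mu+(D\mu^2)'\Big)g .
\end{split}
\]
The potential $2D\mu'+D'\mu$ is bounded. The factor in front of $g$ equals $\dot\lambda\zeta+O(\lambda\zeta)+\lambda^2(D\zeta^2)'$. Since $T\le D'\le\frac32T$, we have $0\le(D\zeta^2)'\lesssim\zeta$.

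Hence, for a large $C$, the right-hand side is non-negative if $\lambda=\lambda_+e^{C\tau}$, and it is non-positive if $\lambda=\lambda_-e^{-C\tau}$ with $\lambda_-\le1$. We choose $\lambda_+$ large and $\lambda_-$ small, so that $Z$ has the corresponding sign at $\tau=0$. Then the maximum principle gives
\begin{equation}\label{ratio1}
p\asymp\zeta g .
\end{equation}

v) Let $a_j=\sup_s|p'|/(\zeta^2g)$, evaluated at $\tau=\tau_j$. For the state $f_j$ we have
\begin{equation}\label{qprime}
|q'|=|T^2p'+T_Ep|\lesssim(1+a_j)F .
\end{equation}
So $|\varrho''|\lesssim(1+a_j)e^{-cu}$, and Lemma~\ref{l_D}.b) gives $|D'''|\lesssim(1+a_j)\zeta$ on $[\tau_j,\tau_{j+1}]$. Now take $\mu=\lambda(\tau)\zeta^2$. Then
\[
(\p_\tau-\cL_2)(\mu g)=\big(\mu_\tau-D\mu''-(3D'+s)\mu'-(3D''+2)\mu\big)g+2(D\mu)'p .
\]
Using \eqref{weq} and \eqref{ratio1}, we obtain
\[
(\p_\tau-\cL_2)(\mu g\pm p')\ge\big(\dot\lambda-C\lambda-C(1+a_j)\big)\zeta^2g .
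\]
Let $\lambda=(1+a_0)e^{3C\tau}$. If $a_j\le\lambda(\tau_j)$, then the right-hand side is non-negative on $[\tau_j,\tau_{j+1}]$, and so $|p'|\le\lambda\zeta^2g$ there. By induction in $j$,
\begin{equation}\label{ratio2}
|p'|\lesssim\zeta^2g\qquad\text{for }\tau\le\tau_* .
\end{equation}
By \eqref{ratio1}--\eqref{ratio2}, all the states $f_j$ are $\kappa_*$-regular, where $\kappa_*$ depends only on $\kappa$ and $\tau_*$.

\subsection{Passing to the limit}

By \eqref{lin}, ii), \eqref{ratio1} and \eqref{ratio2}, the functions $g_\tau$, $g'$ and $g''$ are bounded uniformly in $\delta$. So along a sequence $\delta\to0$ the approximate solutions converge in $C([0,\tau_*];C^1_{\rm loc})$. The limit $g$ is Lipschitz and has bounded $g''$.

Fix $\tau$ and consider the states $f_j$ with $j=\lfloor\tau/\delta\rfloor$. They are $\kappa_*$-regular, so their profiles $F$ are precompact in $C^1_{\rm loc}$ and have a common exponential majorant. Along any convergent subsequence the functions $\varrho$, $\phi$, $T$ and $A$ converge locally uniformly. The limit is a $\kappa_*$-regular steady state with the action profile $g(\tau)$. By Lemma~\ref{l_lip} there is only one such state. We denote it by $\bar f(\tau)$, and note that $\bar f(0)=\bar f_0$.

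It follows that the frozen coefficients converge, pointwise and locally boundedly, to the coefficient $D$ of $\bar f(\tau)$. So $g$ satisfies \eqref{eff} in the sense of distributions. Since $D$ is locally Lipschitz in $s$, the equation holds a.e. Thus $\bar f$ is a solution on $[0,\tau_*]$. By uniqueness, the solutions obtained for different $\tau_*$ agree and define a global solution. The theorem is proved. \qed

\end{document}
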